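\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wk}{{\wedge^k}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title{Flexibility of Lyapunov exponents for symplectic Anosov diffeomorphisms of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

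\begin{abstract}
Let $L$ be a hyperbolic symplectic automorphism of $\T^{2d}$. The positive Lyapunov exponents, with respect to volume, of a smooth symplectic Anosov diffeomorphism homotopic to $L$ add up to at most the topological entropy of $L$. We prove that every list of $d$ distinct positive numbers with a smaller sum occurs. This solves the symplectic form of the strong flexibility problem of Bochi, Katok and Rodriguez Hertz for all simple spectra below the extremal entropy.
\end{abstract}

\tableofcontents

\section{Introduction}

The flexibility program asks whether dynamical invariants take all the values that the known general relations allow. We answer this question, up to boundary cases, for the Lyapunov spectrum of symplectic Anosov diffeomorphisms of tori.

\subsection{Symplectic Anosov diffeomorphisms on tori}

Equip $\T^{2d}=\R^{2d}/\Z^{2d}$ with a translation invariant symplectic form $\omega$ and with the Haar probability measure $m$. Let $L\in GL(2d,\Z)$ preserve $\omega$ and have no eigenvalue of modulus one. Let $f$ be a $C^\infty$ (smooth) symplectic Anosov diffeomorphism homotopic to $L$. The following facts are classical.
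\begin{itemize}
\item The measure $m$ is ergodic \cite{AS}, so the Lyapunov exponents are constant almost everywhere.
\item The exponents come in pairs $\pm\lambda_i(f)$, where $\lambda_1(f)\ge\dots\ge\lambda_d(f)>0$. We call $\lambda(f)=(\lambda_1(f),\dots,\lambda_d(f))$ the \emph{spectrum} of $f$. For $1\le k\le d$,
\begin{equation}\label{eq:limit}
\lambda_1(f)+\dots+\lambda_k(f)=\lim_{n\to\infty}\frac{I^k_n(f)}{n},\qquad\text{where}\quad I^k_n(f)=\int\log\|\wk Df^n\|\,dm .
\end{equation}
\item By Pesin's formula \cite[Theorem 10.4.1]{BP}, the metric entropy is $h_m(f)=\sum_i\lambda_i(f)$.
\item The map $f$ is topologically conjugate to $L$ \cite[Theorem 18.6.1]{KH}. Hence $h_m(f)\le h_{top}(L)=\sum_i\lambda_i(L)$.
\end{itemize}
Therefore $\lambda(f)$ lies in the closure of the open simplex
\[
\Delta(L)=\{\xi\in\R^d:\ \xi_1>\dots>\xi_d>0,\ \ \xi_1+\dots+\xi_d<h_{top}(L)\}.
\]

\begin{question}[Problem 1.3 and Section 1.7.4 in \cite{BKRH}, symplectic strong flexibility]\label{q:main}
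Is there any further restriction on the spectrum of a symplectic Anosov diffeomorphism homotopic to $L$?
\end{question}

For $d=1$ the answer is negative. See \cite{BKRH}, and see \cite{E}, where the exponent of the measure of maximal entropy is prescribed as well. In higher dimensions the published results concern volume-preserving maps. Hu, Jiang and Jiang \cite{HJJ} made the metric entropy arbitrarily small. Bochi, Katok and Rodriguez Hertz \cite[Theorem 1.5]{BKRH} started from a map with a dominated splitting into lines and realized every simple hyperbolic spectrum of the same index that is strictly majorized by the initial one. Carrasco and Saghin \cite{CS} gave examples whose largest exponent exceeds that of the linear part. These constructions are not symplectic, and \cite[Section 1.7.4]{BKRH} leaves the symplectic case open.

There are two difficulties. First, a symplectic deformation that stirs the unstable directions also tilts them toward the stable ones, which endangers the Anosov property. Second, most points of $\Delta(L)$ are typically not majorized by $\lambda(L)$, and our maps have no invariant cones inside the unstable bundle. Without such cones neither lower bounds for the exponents nor their continuity come for free; compare \cite{BV}.

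\subsection{Formulation of the result}

\begin{thmintro}\label{thm:main}
Let $L$ be a hyperbolic symplectic automorphism of $\T^{2d}$ and let $\xi\in\Delta(L)$. There is a smooth symplectic Anosov diffeomorphism $g$ with $\lambda(g)=\xi$ that is Hamiltonian isotopic to $L$. It can be chosen arbitrarily $C^0$-close to $L$ and joined to $L$ by a path of symplectic Anosov diffeomorphisms.
\end{thmintro}

The matrix $L$ may have complex eigenvalues, eigenvalues of equal modulus, or Jordan blocks.

\begin{corollary}
The set of spectra of smooth symplectic Anosov diffeomorphisms homotopic to $L$ has interior $\Delta(L)$ and closure $\overline{\Delta(L)}$. In particular, on this class of maps the infimum of $h_m$ is $0$ and the supremum of $\lambda_1$ is $h_{top}(L)$.
\end{corollary}

We do not decide which points of the boundary of $\Delta(L)$ occur. Theorem~\ref{thm:main} reduces to the following statement.

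\begin{thmintro}\label{thm:family}
Let $\xi\in\Delta(L)$. There is a closed cube $Q\subset\Delta(L)$ centered at $\xi$ with the following property. For every $\eps>0$ there is a family $\{g_p\}_{p\in Q}$ of smooth symplectic Anosov diffeomorphisms such that:
\begin{enumerate}
\item each $g_p$ is Hamiltonian isotopic to $L$, is $\eps$-close to $L$ in $C^0$, and is joined to $L$ by a path of symplectic Anosov diffeomorphisms;
\item the map $p\mapsto\lambda(g_p)$ is continuous;
\item $|\lambda(g_p)-p|\le\eps$ for all $p\in Q$.
\end{enumerate}
\end{thmintro}

Indeed, for small $\eps$ the map $p\mapsto \xi+p-\lambda(g_p)$ sends $Q$ into itself. By Brouwer's theorem it has a fixed point $p$, and then $\lambda(g_p)=\xi$.

\subsection{Outline of the proof}\label{sec:outline}

We first fix notation. Let $\xi\in\Delta(L)$ and put
\[
\lambda=\lambda(L),\qquad \mu=\min(\lambda_d,\xi_d),\qquad c=\mu/4 .
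\]
A small number $\theta\in(0,\mu/8)$, depending only on $d$ and $\mu$, and the cube $Q$ are chosen in the proof of Lemma~\ref{lem:chain}.

The unstable and stable spaces $E^u,E^s$ of $L$ are Lagrangian. We take a basis of $E^u$ and the dual basis of $E^s$, so that $z=(z^u,z^s)$ and $\omega(z,w)=z^u\cdot w^s-z^s\cdot w^u$. Write $\pi z=z^u$. For $G\in GL(d,\R)$ let $\widehat G=\diag(G,(G^{-1})^{\mathsf T})$, and for $\zeta\in\R^d$ let $e^\zeta=\diag(e^{\zeta_1},\dots,e^{\zeta_d})$. By rescaling a real Jordan basis we arrange that
\begin{equation}\label{eq:jordan}
L=\widehat{e^{\lambda}W},\qquad We^\lambda=e^\lambda W,\qquad \|W^{\pm1}\|\le e^\theta,\qquad |\det W|=1 .
\end{equation}
All norms are Euclidean in these coordinates. Thus symplectic matrices satisfy $\|B^{-1}\|=\|B\|$, $\|B^{-1}-B'^{-1}\|=\|B-B'\|$, and $\|\wk B\|\ge1$. Cubes and grids in the torus refer instead to the standard coordinates $x_1,\dots,x_{2d}$. The letter $C$ denotes varying constants that depend only on $L,\omega,\xi$ and the choices above.

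\begin{definition}
Let $K\ge2$ and $\Lambda>0$. A smooth symplectic diffeomorphism $g$ of $\T^{2d}$ is \emph{$(K,\Lambda)$-controlled} if for all $x$, all $0\le s\le n$ and all $v\in E^u$:
\begin{enumerate}[label=\upshape(C\arabic*)]
\item\label{C1} $\|D^2g\|\le K$ and $\|Dg^n(x)\|\le Ke^{\Lambda n}$;
\item\label{C2} $|Dg^s(x)v|\le Ke^{-c(n-s)}|\pi Dg^n(x)v|$;
\item\label{C3} the projection onto $Dg^s(x)E^u$ along $(Dg^{n-s}(g^sx))^{-1}E^s$ has norm at most $K$.
\end{enumerate}
We write $\cU_K$ for the set of smooth symplectic diffeomorphisms $\psi$ with $\|\psi-\id\|_{C^2}\le1/K$.
\end{definition}

\begin{itemize}
\item In Section~\ref{sec:I} we deform $L$ inside a thin strip, so that over most returns to the strip the derivative is a prescribed diagonal matrix. The building block is a twist whose shear has a prescribed value on most of its support and a large value of the opposite sign on the rest. A twist with such a profile is used on $\T^2$ in \cite[Section 2.1]{E}. We nest finitely many twists, in the way laminates are realized in convex integration \cite{MS}. Towers and a final topological argument also appear in \cite{BKRH}. We obtain the correct exponents at a finite time $n$, and the essential point is that $n$ is much larger than $\log K$.
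\end{itemize}

\begin{thmintro}\label{thm:I}
There are constants $\Lambda,C_0$ such that the following holds for every large even $N$, with $K=\exp(C_0N^8)$ and $n=N^9$. There is a smooth family $f_p=L\circ h_p$, $p\in Q$, where $h_p$ is Hamiltonian and $1/N$-close to the identity in $C^0$, and $\|\partial_pf_p\|_{C^1}\le K$. Each $f_p$ is joined to $L$ by a path of symplectic Anosov diffeomorphisms. For all $p\in Q$ and $\psi\in\cU_K$, the map $g=\psi\circ f_p$ satisfies:
\begin{enumerate}[label=\upshape(\Alph*)]
\item $g$ is Anosov and $(K,\Lambda)$-controlled;
\item $|I^k_n(g)/n-(p_1+\dots+p_k)|\le C/N$ for $1\le k\le d$.
\end{enumerate}
\end{thmintro}

\begin{itemize}
\item In Section~\ref{sec:II} we pass from finite to infinite time by one random smooth perturbation. It is known that noise chosen afresh at each iterate prevents cancellations in the derivative \cite{BXY}. Our perturbation is the same at every iterate, but it has infinitely many spatial scales, and each scale acts as fresh noise over one doubling of time. The estimate for one doubling is a fractional moment bound in the spirit of \cite{AM}. Summing over the doublings gives continuity, as in \cite{GS}.
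\end{itemize}

\begin{thmintro}\label{thm:II}
Let $\{f_p\}_{p\in Q}$ be a smooth family of symplectic diffeomorphisms of $\T^{2d}$ with $\|\partial_pf_p\|_{C^1}\le K$. Assume that $\psi\circ f_p$ is $(K,\Lambda)$-controlled for all $p\in Q$ and $\psi\in\cU_K$. For every $n\ge1$ there is $\psi$, joined to the identity by a Hamiltonian isotopy in $\cU_K$, such that for $1\le k\le d$ the function $S_k(p)=\lim_{r\to\infty}I^k_r(\psi\circ f_p)/r$ is continuous and
\[
\Big|S_k(p)-\frac{I^k_n(\psi\circ f_p)}n\Big|\le C\,\frac{\log(Kn)}{n}.
\]
Here $C$ may depend on $\Lambda$, but not on $K$, $n$ or the family.
\end{thmintro}

\begin{itemize}
\item Apply Theorem~\ref{thm:II} to the family of Theorem~\ref{thm:I} with $n=N^9$, and put $g_p=\psi\circ f_p$. Since $\log(Kn)/n\le C/N$, formula \eqref{eq:limit} shows that $\lambda(g_p)$ is continuous in $p$ and within $C/N$ of $p$. This proves Theorem~\ref{thm:family}.
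\end{itemize}

\subsection{Further questions}

What remains of Question~\ref{q:main} is the boundary of the simplex.

\begin{question}
For a given $L$, which spectra with a repeated entry, or with sum equal to $h_{top}(L)$, belong to smooth symplectic Anosov diffeomorphisms homotopic to $L$?
\end{question}

Our method does not apply there, since Brouwer's theorem needs a neighborhood of the target. It would also be interesting to know whether $g$ in Theorem~\ref{thm:main} can be taken real analytic.

\section{Construction I}\label{sec:I}

We derive Theorem~\ref{thm:I} from the lemmas of this section and then prove the lemmas. Throughout, $N$ is large and even,
\[
T=N^8,\qquad K=e^{C_0T},
\]
and $C_0$ is chosen after all other constants.

\begin{proof}[Proof of Theorem~\ref{thm:I}]
The maps $h_p$ are defined in Section~\ref{sec:nested}. They are Hamiltonian and preserve every cube of a grid of side at most $2^{-T}$. Lemma~\ref{lem:nested} gives the bound on $\partial_pf_p$. Lemma~\ref{lem:control} gives (A) and the path to $L$. Lemma~\ref{lem:finite} gives (B).
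\end{proof}

\subsection{Chains of transvections}

For $v\in\R^{2d}$ put $N_vz=\omega(v,z)v$, and let $T_v(a)=I+aN_v$ be the corresponding symplectic transvection. For $\tau>0$ let $\cH(\tau)$ be the set of symplectic matrices $B$ such that
\[
|z^s|\le|z^u|\quad\Longrightarrow\quad |(Bz)^u|\ge e^{\tau}|z^u|\ \text{ and }\ |(Bz)^s|\le e^{-\tau}|(Bz)^u|,
\]
and such that $B^{-1}$ has the same property with $u$ and $s$ exchanged. By \eqref{eq:jordan}, $L\in\cH(2c)$. There is $\eps_0>0$ such that, for $t\ge1$ and symplectic $B'$,
\begin{equation}\label{eq:open}
B\in\cH(2ct)\ \text{ and }\ \|B'-B\|\le\eps_0\quad\Longrightarrow\quad B'\in\cH(ct).
\end{equation}
Indeed, on the cone $|z^s|\le|z^u|$ we have $|B'z-Bz|\le\sqrt2\,\eps_0e^{-2ct}|(Bz)^u|$, and likewise for the inverses.

\begin{lemma}\label{lem:chain}
There are a cube $Q\subset\Delta(L)$ centered at $\xi$ and constants $J,C_1$ with the following property. For every large integer $t$ there are unit vectors $v_1,\dots,v_J$ and smooth functions $a_1,\dots,a_J$ on $Q$, with $\|a_j\|_{C^1}\le e^{C_1t}$, such that the matrices $B_j=L^tT_{v_1}(a_1)\cdots T_{v_j}(a_j)$ satisfy:
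\begin{enumerate}
\item $B_J=\widehat{\Sigma e^{tp}}$ for all $p\in Q$, where $\Sigma=\diag(\pm1,1,\dots,1)$;
\item for $1\le j\le J$ and $-t^5\le\sigma\le1$, the matrix $B_{j-1}T_{v_j}(\sigma a_j)$ lies in $\cH(2ct)$ and has norm at most $e^{C_1t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $C_d$ denotes constants depending only on $d$. A \emph{chain} is a finite list of transvections $T_{w_1}(b_1),T_{w_2}(b_2),\dots$. Its \emph{partial products} are the matrices
\[
X=T_{w_1}(b_1)\cdots T_{w_{j-1}}(b_{j-1})\,T_{w_j}(\sigma b_j),\qquad -t^5\le\sigma\le1 .
\]
Let $X^{uu}$ be the upper left $d\times d$ block of $X$. We call $G\in GL(d,\R)$ \emph{reachable} if $\widehat G$ is the product of a chain with at most $C_d$ terms, all of whose partial products satisfy
\begin{equation}\label{eq:tame}
\|X\|\le e^{C_d\theta t},\qquad\|(X^{uu})^{-1}\|\le e^{C_d\theta t}.
\end{equation}
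Since $(\widehat GX)^{uu}=GX^{uu}$, a product of $C_d$ reachable matrices is reachable. We take $t$ so large that $t^5\le e^{\theta t}$.

\emph{Step 1: elementary matrices.} Let $G=I+aE_{ij}$, where $E_{ij}$ is a matrix unit, $i\ne j$, and $|a|\le e^{C_d\theta t}$. The vectors $w_\pm=(e_i,\pm e_j)$ satisfy $\omega(w_+,w_-)=0$, and $N_{w_-}-N_{w_+}=2\diag(E_{ij},-E_{ji})$. Hence
\[
\widehat G=T_{w_-}(a/2)\,T_{w_+}(-a/2).
\]
For every partial product, $X^{uu}=I+bE_{ij}$ with $|b|\le t^5|a|$. So $G$ is reachable.

\emph{Step 2: determinant one.} We use the identity
\begin{equation}\label{eq:four}
\begin{pmatrix}\kappa&0\\0&\kappa^{-1}\end{pmatrix}=
\begin{pmatrix}1&1\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\\kappa-1&1\end{pmatrix}
\begin{pmatrix}1&-\kappa^{-1}\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\\kappa(1-\kappa)&1\end{pmatrix}.
\end{equation}
Apply it in the coordinate planes $(i,i+1)$ of $\R^d$. By Step 1, every positive diagonal $G$ with $\det G=1$ and $\|G^{\pm1}\|\le e^{C_d\theta t}$ is reachable.

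Now let $G\in SL(d,\R)$ be arbitrary with $\|G^{\pm1}\|\le e^{\theta t}$. Write it as a product of a rotation, a positive diagonal matrix and a unipotent triangular matrix. The unipotent factor is a product of $C_d$ elementary matrices with entries at most $e^{2\theta t}$. The rotation is a product of $C_d$ rotations of coordinate planes by angles at most $\pi/2$ in absolute value, and each of these is a product of three elementary matrices with entries at most $1$. So $G$ is reachable.

\emph{Step 3: decreasing the determinant.} Let $G=\diag(\kappa,1,\dots,1)$ with $e^{-d\theta t}\le\kappa\le1$. Apply \eqref{eq:four} in the symplectic plane $(z^u_1,z^s_1)$, where its factors are transvections along $(e_1,0)$ and $(0,e_1)$. The upper left entries of the four kinds of partial products are
\[
1,\qquad 1+\sigma(\kappa-1),\qquad\kappa,\qquad\kappa .
\]
They are all at least $\kappa$, because $\sigma\le1$ and $\kappa\le1$. So $G$ is reachable.

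Together with Step 2, this shows that $e^{t\beta}$ is reachable whenever $\max_i|\beta_i|\le\theta$ and $\sum_i\beta_i\le0$. The vectors of this chain do not depend on $\beta$. Its amplitudes are smooth in $\beta$ and have $C^1$ norm at most $e^{Ct}$.

\emph{Step 4: moving the spectrum.} Fix $\theta$ so that $(C_d+1)\theta\le\mu/8$, for the final value of $C_d$ in \eqref{eq:tame}. Put
\[
\zeta^i=\lambda+\tfrac iq(\xi-\lambda)\quad(0\le i<q),\qquad \zeta^q=p .
\]
Take $q$ large and then $Q$ small. Then, for all $p\in Q$, each difference $\zeta^{i+1}-\zeta^i$ has entries of size at most $\theta$ and negative sum. For $i<q$ put $P_i=\widehat{e^{t\zeta^i/2}}$. These matrices do not depend on $p$, and all entries of these $\zeta^i$ are at least $\mu$.

Choose $\Sigma$ with $\det\Sigma=\det W^t$. We have $L^t=P_0\widehat{W^t}P_0$. Inserting a chain for $W^{-t}\Sigma$ just before the last factor leads to $P_0\widehat\Sigma P_0$. Then, for $i=0,\dots,q-1$, inserting a chain for $e^{t(\zeta^{i+1}-\zeta^i)}$ in the same way leads from $P_i\widehat\Sigma P_i$ to $\widehat{\Sigma e^{t\zeta^{i+1}}}$. Since
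\[
T_w(b)P_i=P_i\,T_{P_i^{-1}w}(b),
\]
each insertion is a right multiplication by a transvection. We normalize its vector and rescale its amplitude. Adding terms with zero amplitude makes the total number $J$ independent of $t$. This gives (1) and all the norm bounds.

Each matrix in (2) has the form $P_iYP_i$, where $Y=\widehat{W^t}X$ or $Y=\widehat\Sigma X$. Thus $\|Y\|$ and $\|(Y^{uu})^{-1}\|$ are at most $y=e^{\mu t/8}$. Let $|z^s|\le|z^u|$, and put $z_1=P_iz$, $z_2=Yz_1$, $z_3=P_iz_2$. For large $t$,
\begin{align*}
|z_1^u|&\ge e^{\mu t/2}|z^u|, & |z_1^s|&\le e^{-\mu t}|z_1^u|,\\
|z_2^u|&\ge |z_1^u|/(2y), & |z_2^s|&\le 2y|z_1^u|\le4y^2|z_2^u|,\\
|z_3^u|&\ge e^{\mu t}|z^u|/(2y), & |z_3^s|&\le4y^2e^{-\mu t}|z_3^u| .
\end{align*}
This is the first condition for $\cH(\mu t/2)=\cH(2ct)$. The lower right block of $Y^{-1}$ is $(Y^{uu})^{\mathsf T}$, so the same computation applies to the inverse.
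\end{proof}

\subsection{Construction I: nested twists in a thin strip}\label{sec:nested}

The next lemma realizes one transvection on most of a cube, with bounds that are polynomial in the amplitude.

\begin{lemma}\label{lem:twist}
Let $v$ be a unit vector, let $\eta>0$ be small, and let $M\ge1/\eta$. There is a smooth family $\{\varphi_a\}_{|a|\le M}$ of Hamiltonian diffeomorphisms with compact support in $(0,1)^{2d}$, with $\varphi_0=\id$. There is also a collection $\mathcal G$ of closed cubes in $(0,1)^{2d}$, taken from a grid of side at least $M^{-C}$ and of total volume at least $1-C\eta$. They satisfy:
\begin{enumerate}
\item for all $a$ and $x$ there is $\sigma\in[-2/\eta,1]$ with $\|D\varphi_a(x)-T_v(\sigma a)\|\le1/M$;
\item $D\varphi_a=T_v(a)$ on the cubes of $\mathcal G$;
\item the derivatives of $\varphi_a(x)$ in $(a,x)$ of orders one and two are at most $M^C$.
\end{enumerate}
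\end{lemma}

\begin{proof}
Fix a smooth function $\beta$ supported in $(0,1)$ with $0\le\beta\le2$ and $\int\beta=1$. Let $w$ be the $1$-periodic function equal to $1-\eta^{-1}\beta(\cdot/\eta)$ on $[0,1]$. It has mean zero, takes values in $[-2/\eta,1]$, and equals $1$ on $[\eta,1]$. Let $F$ be periodic with $F''=w$ and $F(0)=0$.

Let $\chi$ be a cutoff with values in $[0,1]$, supported in $(0,1)^{2d}$, equal to $1$ on $[\eta,1-\eta]^{2d}$, and with $\|\chi\|_{C^r}\le C_r\eta^{-r}$. Put $y(x)=\omega(v,x)$. The Hamiltonian vector field of $y$ is $v$, and $y(v)=0$. For a large number $q$, let $\varphi_a$ be the time-one map of the Hamiltonian $aq^{-2}\chi F(qy)$. Its vector field is
\[
X=aq^{-1}\chi F'(qy)\,v+aq^{-2}F(qy)\,X_\chi .
\]
The following three quantities are at most $M^C/q$, with $C$ independent of $q$:
\[
|X|,\qquad |q\,y(X)|,\qquad \|DX-a\chi\, w(qy)N_v\| .
\]
By the first two bounds, $a\chi\,w(qy)$ changes by at most $M^C/q$ along a trajectory of length one in time. Hence, along the trajectory of $x$,
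\[
DX=\sigma aN_v+E(\tau),\qquad \sigma=\chi(x)\,w(qy(x)),\qquad\|E(\tau)\|\le M^C/q .
\]
Write the derivative of the time-$\tau$ map as $Z(\tau)=T_v(\tau\sigma a)Y(\tau)$. Then
\[
Y'=T_v(-\tau\sigma a)\,E\,T_v(\tau\sigma a)\,Y,
\]
and the coefficient here is at most $M^C/q$. Taking $q$ to be a sufficiently high fixed power of $M$ gives (1), together with $\|Z(\tau)^{\pm1}\|\le M^C$.

The other derivatives in (3) solve inhomogeneous linear equations with propagator $Z(\tau)Z(\tau')^{-1}$. The inhomogeneous terms are polynomials in derivatives of $X$ and in lower order derivatives of the flow. Variation of constants gives (3).

On $[2\eta,1-2\eta]^{2d}$ we have $\varphi_a(x)=x+aq^{-1}F'(qy(x))v$, so $D\varphi_a=T_v(a\,w(qy))$ there. Take a grid of side $\eta/q$. Let $\mathcal G$ consist of those of its cubes that lie in $[2\eta,1-2\eta]^{2d}$ and on which $w(qy)\equiv1$. The remaining points of the unit cube are within $C\eta$ of its boundary or have $qy$ within $C\eta$ of an integer. They have volume at most $C\eta$.
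\end{proof}

Consider the strip
\[
U=\{x\in\T^{2d}:0<x_1<N^{-6}\},
\]
and the grid on $\T^{2d}$ of side $1/\lceil(2\|L\|)^T\rceil$. An open cube $P$ of this grid, with center $x_P$, is \emph{active of height $t$} if:
\begin{itemize}
\item $x_P\in U$, its first return time to $U$ under $L$ is $t$, and $N\le t\le T$;
\item $\dist(L^sx_P,\partial U)\ge N^{-18}$ for $0\le s\le t$.
\end{itemize}
Note that $L^sP$ has diameter at most $C2^{-T}$ for $0\le s\le T$. In particular, active cubes lie in $U$.

Let $P$ be active of height $t$, and take $v_j,a_j$ from Lemma~\ref{lem:chain} for this $t$. Apply Lemma~\ref{lem:twist} to each $v_j$ with
\[
\eta=N^{-4},\qquad M=e^{(C_1+1)T}.
\]
Call $P$ the cube of generation $0$. For $j=1,\dots,J$, identify each cube of generation $j-1$ with the unit cube by a homothety. In it, place a copy of the twist $\varphi_{a_j(p)}$ and a copy of the collection $\mathcal G$ associated with $v_j$. The new cubes form generation $j$. Let $\varphi^{(j)}$ be the union of these copies of the twist, extended by the identity. Define
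\[
h_p=\varphi^{(1)}\circ\dots\circ\varphi^{(J)}\ \text{ on each active cube},\qquad h_p=\id\ \text{ elsewhere}.
\]
The cubes do not depend on $p$, so $h_p$ is a smooth family of Hamiltonian diffeomorphisms. Let $\Gamma$ be the union of all cubes of generation $J$.

We join the identity to $h_p$ by turning on the amplitudes one at a time. This path consists of the maps built from the amplitudes $(a_1,\dots,a_{j-1},\tau a_j,0,\dots,0)$, where $1\le j\le J$ and $0\le\tau\le1$.

\begin{lemma}\label{lem:nested}
Let $h$ be any map on this path, and let $x$ lie in an active cube of height $t$.
\begin{enumerate}
\item $L^tDh(x)$ is within $e^{-T}$ of a matrix in $\cH(2ct)$ of norm at most $e^{C_1t}$.
\item If $h=h_p$ and $x\in\Gamma$, then $L^tDh(x)=\widehat{\Sigma e^{tp}}$.
\item $\|D^2h\|\le e^{CT}$ and $\|\partial_ph_p\|_{C^1}\le e^{CT}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h=h_p$, and let $j\le J$ be the largest index such that $x$ lies in a cube of generation $j-1$. The maps $\varphi^{(i)}$ with $i>j$ are the identity near $x$. Each $\varphi^{(i)}$ preserves the cubes of generation $i-1$, and its derivative is $T_{v_i}(a_i)$ on the cubes of generation $i$. Therefore
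\[
L^tDh(x)=B_{j-1}\,D\varphi^{(j)}(x).
\]
Since $2/\eta\le t^5$, statements (1) and (2) follow from Lemmas~\ref{lem:chain} and~\ref{lem:twist}. For the other maps on the path, use the same argument with $J$ replaced by the last index that is turned on. All cubes have side at least $e^{-CT}$ and $J$ is fixed, so (3) follows from Lemma~\ref{lem:twist}(3).
\end{proof}

\subsection{Estimation of hyperbolicity in Construction I}

In this subsection $g=\psi\circ L\circ h$, where $\psi\in\cU_K$ and $h$ is any map on the path above. If $r\le T$ and the points $x,\dots,g^{r-1}x$ lie outside the active cubes, then $g^r=(\psi\circ L)^r$ near $x$. Hence
\begin{equation}\label{eq:free}
\dist(g^rx,L^rx)\le e^{CT}/K,\qquad\|Dg^r(x)-L^r\|\le e^{CT}/K .
\end{equation}

Now let $x$ lie in an active cube $P$ of height $t$. Then $h(x)\in P$. By induction on $s\le t$, we have $g^sx=(\psi\circ L)^sh(x)$, and this point is at distance less than $N^{-18}$ from $L^sx_P$. Consequently,
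\begin{equation}\label{eq:block}
g^sx\notin U\ \ (0<s<t),\qquad g^tx\in U,\qquad\|Dg^t(x)-L^tDh(x)\|\le e^{CT}/K .
\end{equation}
The constants $C$ in \eqref{eq:free} and \eqref{eq:block} do not depend on $C_0$.

\begin{lemma}\label{lem:control}
There is $\Lambda$ such that, if $C_0$ is large, then $g$ is Anosov and $(K,\Lambda)$-controlled. Moreover,
\begin{equation}\label{eq:growth}
\|Dg^n\|\le e^{\Lambda(n+T)}\quad\text{for all }n\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Divide an orbit into \emph{blocks}. A visit to an active cube of height $t$ starts a block of length $t$. By \eqref{eq:block}, this block contains no other such visit. Every remaining time is a block of length one.

By \eqref{eq:open}, \eqref{eq:free}, \eqref{eq:block} and Lemma~\ref{lem:nested}, the derivative over any block of length $t$ lies in $\cH(ct)$. We choose $\Lambda$, independent of $N$ and $C_0$, so that $\|L\|\le e^{\Lambda}$ and so that the derivative over a block of length $t$, or over an initial part of it, has norm at most $e^{\Lambda t}$.

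Apply the cone criterion for sequences of linear maps \cite[Proposition 6.2.12]{KH} to the blocks of a two-sided orbit. It gives an invariant splitting with uniform exponential contraction and expansion at the ends of the blocks. Blocks have length at most $T$, so the estimates extend to all times with uniform constants. Thus $g$ is Anosov.

Now divide the forward orbit of $x$ in the same way, at times $0=\tau_0<\tau_1<\cdots$. This gives \eqref{eq:growth}, and \ref{C1} follows using Lemma~\ref{lem:nested}(3).

Conditions \ref{C2} and \ref{C3} are trivial for $n=0$. Let $n\ge1$ and $s\le n$. Choose $l\le i$ with
\[
\tau_l\le s\le\tau_{l+1},\qquad \tau_i<n\le\tau_{i+1},
\]
and put $r=\tau_{i+1}-n$. The orbit meets no active cube at the times $n,\dots,\tau_{i+1}-1$. So, for large $C_0$, \eqref{eq:free} gives
\begin{equation}\label{eq:tail}
\|Dg^r(g^nx)-L^r\|\le\tfrac14e^{-\Lambda T}.
\end{equation}

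Let $v\in E^u$ and $z_j=Dg^{\tau_j}(x)v$. All $z_j$ lie in the cone $|z^s|\le|z^u|$, and $|\pi z_{i+1}|\ge e^{c(n-s)}|\pi z_l|$. We also have $|Dg^s(x)v|\le\sqrt2\,e^{\Lambda T}|\pi z_l|$. Finally, \eqref{eq:tail} holds for the inverse matrices too, so
\[
|\pi Dg^n(x)v|\ge\tfrac12e^{-\Lambda T}|\pi z_{i+1}| .
\]
These three inequalities give \ref{C2}.

By \eqref{eq:tail}, the space $Dg^r(g^nx)E^s$ lies in the cone $|z^u|\le|z^s|$. Its preimage at time $\tau_l$ therefore lies in the cone $|z^u|\le e^{-c}|z^s|$, while $Dg^{\tau_l}(x)E^u$ lies in the cone $|z^s|\le|z^u|$. So the projection in \ref{C3} has norm at most $C$ at time $\tau_l$. At time $s$ it has norm at most $Ce^{2\Lambda T}\le K$.
\end{proof}

\subsection{Estimation of the finite-time exponents in Construction I}

We first show that almost all visits to the strip take place in $\Gamma$. Put
\[
V_j=\{x:L^sx\notin U\text{ for }1\le s\le j\}.
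\]

\begin{lemma}\label{lem:strip}
We have $m(V_T)\le N^{-2}$ and $m(U\setminus\Gamma)\le CN^{-10}$.
\end{lemma}

\begin{proof}
A rational eigenvalue of $L^s$ would be $\pm1$, so for $s\neq0$ there is none. Hence the integer linear forms $x_1\circ L^s$ are pairwise non-proportional. It follows that the sets $L^{-s}U$ are pairwise independent. Chebyshev's inequality gives $m(V_j)\le N^6/j$, which includes the first claim.

By pairwise independence, the points of $U$ with return time less than $N$ have measure at most $N^{-11}$. The points of $U$ with return time greater than $T$ form the set $U\cap V_T$. Since $L^{-1}(V_j\setminus U)=V_{j+1}$, we have $m(U\cap V_j)=m(V_j)-m(V_{j+1})$. This quantity does not increase with $j$. Summing over $T/2\le j<T$ gives
\[
m(U\cap V_T)\le\frac2T\,m(V_{T/2})\le\frac{4N^6}{T^2}=4N^{-10}.
\]
The points with $\dist(L^sx,\partial U)<2N^{-18}$ for some $0\le s\le T$ have measure at most $CN^{-10}$.

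Almost every other point of $U$ lies in an active cube. The set $\Gamma$ fills all but a fraction $C\eta$ of each active cube, and $\eta\,m(U)=N^{-10}$.
\end{proof}

\begin{lemma}\label{lem:finite}
Let $C_0$ be large, let $g=\psi\circ L\circ h_p$ with $\psi\in\cU_K$, and let $n=N^9$. Then
\[
|I^k_n(g)/n-(p_1+\dots+p_k)|\le C/N .
\]
\end{lemma}

\begin{proof}
Call $x$ \emph{regular} if its $g$-orbit enters $U$ by time $T$ and avoids $U\setminus\Gamma$ up to time $n$. If the first condition fails, then by \eqref{eq:free} either $x\in V_T$ or some $L^sx$ with $s\le T$ is within $N^{-18}$ of $\partial U$. Since $g$ preserves $m$, the second condition fails on a set of measure at most $(n+1)\,m(U\setminus\Gamma)$. By Lemma~\ref{lem:strip}, the irregular points have measure at most $C/N$. On them we use only $0\le\log\|\wk Dg^n\|\le Cn$, which follows from \eqref{eq:growth}.

Let $x$ be regular. By \eqref{eq:block}, its orbit up to time $n$ consists of an initial piece of length at most $T$, then at most $N^8$ consecutive blocks that start in $\Gamma$, and then a final piece of length at most $T$. By \eqref{eq:growth}, the two end pieces change $\log\|\wk Dg^n(x)\|$ by at most $CT$.

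Put $S=p_1+\dots+p_k$. Let $\gamma>0$ be a lower bound on $Q$ for $2p_d$ and for all $p_i-p_{i+1}$. Let $B$ be the derivative over a block of length $t$ that starts in $\Gamma$. By \eqref{eq:block} and Lemma~\ref{lem:nested}(2), $e^{-tS}\wk B$ is within $1/N$ of a diagonal matrix. The entry of this matrix at $e_1\wedge\dots\wedge e_k$ is $\pm1$, and its other entries are at most $e^{-\gamma N}$ in absolute value.

Thus $e^{-tS}\wk B$ has norm at most $1+1/N$. It preserves the cone of vectors whose distinguished coordinate is at least as large as the norm of the remaining part. On this cone it multiplies the size of that coordinate by at least $1-2/N$. So the product of these normalized matrices over all the blocks has norm between $e^{-3N^7}$ and $e^{N^7}$. Altogether,
\[
\big|\log\|\wk Dg^n(x)\|-nS\big|\le CT=Cn/N .\qedhere
\]
\end{proof}

\section{Construction II}\label{sec:II}

We again begin by deducing the theorem from the lemmas that follow. In this section $K\ge2$ and $n\ge1$ are arbitrary, and constants may depend on $\Lambda$. Let $A$ be a large constant, chosen after all the others, and put
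\begin{equation}\label{eq:scales}
n_j=2^jn,\qquad \ell_j=1/\lceil(Kn_j)^A\rceil,\qquad\delta_j=\ell_j^{\,2j+8}\qquad(j\ge0).
\end{equation}
Section~\ref{sec:noise} defines a random map $\psi$, joined to the identity by a Hamiltonian isotopy in $\cU_K$. For $g_p=\psi\circ f_p$ consider the \emph{defects}
\[
D^k_j(p)=2I^k_{n_j}(g_p)-I^k_{2n_j}(g_p).
\]
They are nonnegative by subadditivity.

\begin{proof}[Proof of Theorem~\ref{thm:II}]
By Lemma~\ref{lem:uniform}, there is a realization of $\psi$ such that $D_j^k(p)\le C\log(1/\delta_j)$ for all $j$, $k$ and $p$. Telescoping gives
\[
\frac{I^k_n(g_p)}n-S_k(p)=\sum_{j\ge0}\frac{D^k_j(p)}{2n_j}\le C\sum_{j\ge0}\frac{(j+4)\big(\log(Kn)+j\big)}{2^jn}\le C\,\frac{\log(Kn)}n .
\]
The terms of the series are nonnegative and continuous in $p$, and it converges uniformly on $Q$. Hence $S_k$ is continuous.
\end{proof}

\subsection{Construction II: a random perturbation at all scales}\label{sec:noise}

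Divide $\T^{2d}$ into closed cubes $P$ of side $\ell_j$, called cubes of \emph{level} $j$. The \emph{core} of $P$ is the set of its points at distance at least $\ell_j^2$ from $\partial P$. Let $\chi_P$ be a cutoff supported in the interior of $P$, equal to $1$ at distance at least $\ell_j^2/2$ from $\partial P$, and with $\|\chi_P\|_{C^r}\le C_r\ell_j^{-2r}$.

For each $P$ choose a polynomial $H_P$ of degree at most two without constant term. The coefficients are uniformly distributed in $[-\delta_j,\delta_j]$, and all of them, for all cubes of all levels, are independent. With $x_P$ the center of $P$, put
\[
H_j(x)=\sum_{P\text{ of level }j}\chi_P(x)\,H_P(x-x_P).
\]
Let $\psi_j$ be the time-one map of $H_j$. It preserves every cube of level $j$.

We have $\|H_j\|_{C^r}\le C_r\ell_j^{\,2j+8-2r}$. For each $r$ this decays faster than any exponential in $j$. Run the flow of $H_j$, smoothly reparametrized, during the time interval $[1-2^{-j},1-2^{-j-1}]$. The resulting Hamiltonian is smooth on $[0,1]\times\T^{2d}$, and its time-one map is
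\[
\psi=\cdots\circ\psi_2\circ\psi_1\circ\psi_0 .
\]
Since $\sum_j\|H_j\|_{C^3}\le C\sum_j\ell_j^2$, for large $A$ the whole isotopy lies in $\cU_K$. So do all compositions of consecutive factors. In particular, $g_p$ is $(K,\Lambda)$-controlled for every realization.

On the core of $P$, the map $\psi_j$ is the time-one map of $H_P(\cdot-x_P)$. It is therefore an affine symplectic map
\[
\alpha_P(y)=x_P+R_P(y-x_P)+b_P .
\]
Let $\nu$ be the dimension of the affine symplectic group, and let $dR$ be the Haar measure on $Sp(2d,\R)$. The exponential map is a local diffeomorphism at zero. Hence $(R_P,b_P)$ has density at most $C\delta_j^{-\nu}$ with respect to $dR\,db$. For fixed $y$, passing from $b_P$ to $\alpha_P(y)$ is a translation that depends on $R_P$. So, with $\Omega=\{R\in Sp(2d,\R):\|R\|\le2\}$,
\begin{equation}\label{eq:density}
(R_P,\alpha_P(y))\ \text{ has density at most }C\delta_j^{-\nu}\text{ on }\Omega\times\T^{2d}.
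\end{equation}

\subsection{Estimation of recurrence in Construction II}

We need to know that an orbit rarely meets the same small cube twice. The next lemma is deterministic. Its polynomial dependence on $K$ is what allows the choice \eqref{eq:scales}.

\begin{lemma}\label{lem:recurrence}
If $g$ is $(K,\Lambda)$-controlled, then for all $t\ge1$ and $r>0$,
\[
m\{x:\dist(g^tx,x)\le r\}\le K^Cr .
\]
\end{lemma}

\begin{proof}
Put $t_0=\lceil c^{-1}\log(2K)\rceil$, and assume first that $t\ge t_0$. Lift $g$ to $\R^{2d}$. Fix $y\in E^s$ and define $\Theta\colon E^u\to E^u$ by $\Theta(u)=\pi g^t(u,y)$. By \ref{C2} with $s=0$, we have $\|(D\Theta)^{-1}\|\le Ke^{-ct}\le1/2$. By Hadamard's global inverse function theorem, $\Theta$ is a diffeomorphism. Put $x_s(w)=g^s(\Theta^{-1}w,y)$. By \ref{C2},
\[
\|Dx_s\|\le Ke^{-c(t-s)}\qquad(0\le s\le t).
\]

Let $\mathcal J(w)=|\det D\Theta(\Theta^{-1}w)|$, and let $\Pi_s$ be the projection in \ref{C3} for the point $x_0(w)$ and $n=t$. Explicitly,
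\[
\Pi_s=Dg^s(x_0)|_{E^u}\,(D\Theta)^{-1}\,\pi\,Dg^{t-s}(x_s).
\]
The product rule and Jacobi's formula give, for $e\in E^u$,
\[
\partial_e\log\mathcal J=\sum_{s=0}^{t-1}\tr\Big(\Pi_s\,Dg(x_s)^{-1}\,D^2g(x_s)(Dx_s\,e,\,\cdot\,)\Big).
\]
By \ref{C1}, \ref{C3} and the bound on $Dx_s$, the function $\log\mathcal J$ is $K^C$-Lipschitz.

Partition $E^u$ into cubes $O$ of side $\rho=K^{-C}$, with $C$ so large that two things hold on each $O$. First, $\mathcal J$ varies by a factor of at most $2$. Second, $x_t-x_0$ varies by less than a third of the length of the shortest nonzero vector of $\Z^{2d}$. We may assume that $r\le\rho$ and that $2r$ is also less than a third of that length.

Let $Z$ be the set of $w\in O$ for which $x_t(w)-x_0(w)$ is within $r$ of $\Z^{2d}$. The nearby integer vector is the same for all $w\in Z$. Applying $\pi$, we find for $w,w'\in Z$ that
\[
|w-w'|\le|\Theta^{-1}w-\Theta^{-1}w'|+2r\le\tfrac12|w-w'|+2r .
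\]
So $Z$ has diameter at most $4r$. Hence $\Theta^{-1}Z$ occupies a fraction at most $Cr/\rho$ of $\Theta^{-1}O$.

The sets $\Theta^{-1}O$ partition $E^u$ and have uniformly bounded diameter. Sum over those that meet a large ball of $E^u$, and integrate over $y$ in a large ball of $E^s$. The lift of $\{x:\dist(g^tx,x)\le r\}$ is $\Z^{2d}$-periodic, so its density in $\R^{2d}$ equals its measure. This measure is therefore at most $Cr/\rho$.

If $t<t_0$, choose a multiple $t'$ of $t$ in $[t_0,2t_0]$. By \ref{C1}, the inequality $\dist(g^tx,x)\le r$ implies
\[
\dist(g^{t'}x,x)\le2t_0Ke^{2\Lambda t_0}r\le K^Cr,
\]
and the first case applies.
\end{proof}

\subsection{Estimation of the defects in Construction II}

\begin{lemma}\label{lem:moment}
There is $b>0$ such that for $1\le k\le d$ and all symplectic matrices $X,Y$,
\[
\int_\Omega\left(\frac{\|\wk Y\|\,\|\wk X\|}{\|\wk(YRX)\|}\right)^bdR\le C .
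\]
\end{lemma}

\begin{proof}
By the Cartan decomposition, a symplectic matrix has the form $O_1\widehat{e^\zeta}O_2$, where $O_1,O_2$ are orthogonal and symplectic and $\zeta_1\ge\dots\ge\zeta_d\ge0$. Both $\Omega$ and $dR$ are invariant under left and right multiplication by such $O_i$. So we may assume that $X$ and $Y$ are of the form $\widehat{e^\zeta}$.

Let $M_k$ denote the upper left $k\times k$ minor. Then
\[
\|\wk(YRX)\|\ge|M_k(YRX)|=\|\wk Y\|\,\|\wk X\|\,|M_k(R)| .
\]
The function $M_k$ is real analytic and not identically zero on the connected group $Sp(2d,\R)$. Hence $|M_k|^{-b}$ is integrable on the compact set $\Omega$ for small $b>0$.
\end{proof}

Let $\mathbb E_j$ and $\mathbb P_j$ denote expectation and probability with respect to the coefficients of level $j$, all other levels being fixed.

\begin{lemma}\label{lem:mean}
If $A$ is large, then $\mathbb E_jD^k_j(p)\le C\log(1/\delta_j)$ for all $j,k,p$ and all values of the other levels.
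\end{lemma}

\begin{proof}
Write $t=n_j$, $\ell=\ell_j$ and $\delta=\delta_j$. Write $\psi=\Phi\circ\psi_j\circ\Phi'$, where $\Phi,\Phi'\in\cU_K$ do not depend on level $j$. We replace $g_p$ by its conjugate
\[
g=\Phi^{-1}\circ g_p\circ\Phi=\psi_j\circ G,\qquad G=\Phi'\circ f_p\circ\Phi .
\]
This changes the defect by at most $C$. The conclusion of Lemma~\ref{lem:recurrence} and the bound on derivatives of iterates in \ref{C1} remain true up to constant factors. The map $G$ does not depend on level $j$.

For $x\in\T^{2d}$ put
\[
y=G(g^{t-1}x),\qquad X=D(G\circ g^{t-1})(x),\qquad R=D\psi_j(y),\qquad Y=Dg^t(\psi_j(y)).
\]
Then $\psi_j(y)=g^tx$, $Dg^t(x)=RX$ and $Dg^{2t}(x)=YRX$. Since $\|R\|\le2$ and $g$ preserves $m$,
\[
D^k_j(p)\le C+\int F(Y,R,X)\,dm(x),\qquad F(Y,R,X)=\log\frac{\|\wk Y\|\,\|\wk X\|}{\|\wk(YRX)\|}.
\]
For any symplectic $X,Y$ and any $R\in\Omega$, we have $F\ge-k\log2$. Along the orbits of $g$ we have $F\le C(t+\log K)$, by \ref{C1}.

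Let $P$ be the cube of level $j$ that contains $y$; it also contains $g^tx$. Call $x$ \emph{exceptional} if $y$ is not in the core of $P$, or if $g^sx\in P$ for some $s\ne t$ with $1\le s\le2t$. By Lemma~\ref{lem:recurrence}, for every realization the exceptional points have measure at most $C\ell+tK^C\ell$. For large $A$, they contribute at most $1$ to the integral.

Let $g_P$ be the map obtained from $g$ by setting $H_P=0$. For $y,z\in\T^{2d}$ define
\[
X_P(y)=D(G\circ g_P^{t-1})\big((G\circ g_P^{t-1})^{-1}y\big),\qquad Y_P(z)=Dg_P^t(z).
\]
These functions do not depend on $H_P$. If $x$ is not exceptional, then $g_P=g$ near $g^{s-1}x$ for all $s\ne t$ with $1\le s\le2t$. In that case
\[
X=X_P(y),\qquad R=R_P,\qquad Y=Y_P(\alpha_P(y)).
\]
The change of variable $x\mapsto y$ preserves $m$, and $F+k\log2\ge0$. So the non-exceptional points contribute at most
\[
\sum_P\int_{\text{core of }P}\Big(F\big(Y_P(\alpha_P(y)),R_P,X_P(y)\big)+k\log2\Big)\,dm(y).
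\]
Fix $P$, $y$, and all coefficients except those of $H_P$. By \eqref{eq:density} and Lemma~\ref{lem:moment}, the expectation of $e^{bF}$ is at most
\[
C\delta^{-\nu}\int_{\T^{2d}}\int_\Omega e^{bF(Y_P(z),R,X_P(y))}\,dR\,dm(z)\le C\delta^{-\nu}.
\]
By Jensen's inequality, the expectation of $F$ is at most $b^{-1}\log(C\delta^{-\nu})\le C\log(1/\delta)$. Integrating over $y$ and summing over $P$ completes the proof.
\end{proof}

It remains to make this bound hold for all parameters at once. We use McDiarmid's inequality \cite{McD} in the following form. Suppose that a function $Z$ of $q$ independent random variables changes by at most $\kappa$ when one variable is changed. Then
\[
\mathbb P(Z\ge\mathbb EZ+1)\le\exp\big(-2/(q\kappa^2)\big).
\]

\begin{lemma}\label{lem:uniform}
If $A$ is large, then with positive probability $D^k_j(p)\le C\log(1/\delta_j)$ for all $j\ge0$, $1\le k\le d$ and $p\in Q$.
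\end{lemma}

\begin{proof}
Fix $j,k,p$. Changing one polynomial $H_P$ of level $j$ changes $g_p$ only on a closed set of measure $\ell_j^{2d}$. The derivatives $Dg_p^{n_j}(x)$ and $Dg_p^{2n_j}(x)$ are unchanged unless the orbit of $x$ meets this set before time $2n_j$. Such points have measure at most $2n_j\ell_j^{2d}$. By \ref{C1}, the defect changes by at most
\[
\kappa=(Kn_j)^C\ell_j^{2d}.
\]
There are $q=\ell_j^{-2d}$ cubes of level $j$, and $2d\ge2$. For large $A$, McDiarmid's inequality gives
\[
\mathbb P_j\big(D^k_j(p)\ge\mathbb E_jD^k_j(p)+1\big)\le\exp(-1/\ell_j).
\]
By Lemma~\ref{lem:mean}, the event $D_j^k(p)\ge C\log(1/\delta_j)+1$ has unconditional probability at most $\exp(-1/\ell_j)$.

The chain rule, \ref{C1}, and the bound $\|\partial_pf_p\|_{C^1}\le K$ show that $p\mapsto D^k_j(p)$ is $K^{Cn_j}$-Lipschitz for every realization. So there is a fixed set of at most $K^{Cn_j}$ parameters such that every value of $D_j^k$ is within $1$ of its value at one of them. For large $A$,
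\[
\sum_{j\ge0}d\,K^{Cn_j}\exp\big(-(Kn_j)^A\big)<1 .
\]
Hence, with positive probability, $D^k_j(p)\le C\log(1/\delta_j)+2$ for all $j$, $k$ and $p$.
\end{proof}

\end{document}
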